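\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notrem}[theorem]{Notation and Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\py}{py}
\DeclareMathOperator{\qp}{qp}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title[The exact Pythagoras number of real forms]{On the exact Pythagoras number of real forms in many variables}
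\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Pythagoras number $\py(n,2d)$ is the least $k$ such that every sum of squares of real forms of degree $d$ in $n$ variables is a sum of $k$ squares. Choi, Lam and Reznick proved in 1995 that this number satisfies $\binom{k+1}{2}\le\binom{n+2d-1}{2d}$. We show that their dimension count gives the exact value. For every sufficiently large $n$, the number $\py(n,2d)$ is the largest $k$ satisfying this inequality for all $d$ outside a set of density zero, and it differs from that $k$ by at most one for all large $d$. In particular, the lower bound given by quadratic persistence misses the Pythagoras numbers of these Veronese varieties by a positive proportion.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^r$ be a totally real variety spanning $\PP^r$. Its \emph{Pythagoras number} $\py(X)$ is the least $k$ such that every sum of squares of real linear forms on $X$ can be rewritten with $k$ squares. The classical case is that of Veronese varieties, where $\py(n,2d):=\py(\nu_d(\PP^{n-1}))$ is the largest length of a sum of squares of degree $2d$ in $n$ variables. Put
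\[
N=\binom{n+2d-1}{2d},\qquad \Lambda=\Lambda(n,2d)=\frac{\sqrt{8N+1}-1}{2},
\]
so that $\Lambda(\Lambda+1)/2=N$. The pairwise products of the forms in a shortest representation are linearly independent, and this gives the following bound.

\begin{thmintro}[\cite{CLR}]\label{thm:CLR}
For all $n$ and $d$, we have $\py(n,2d)\le\lfloor\Lambda\rfloor$.
\end{thmintro}

The same count is known in semidefinite programming as the Barvinok--Pataki bound \cite{Bar,Pat}. The best general lower bounds come from prescribing real zeros. Blekherman, Sinn, Smith and Velasco \cite{BSSV} defined the \emph{quadratic persistence} $\qp(X)$ as the least number of points of $X$ from which one must project in order that the image lies on no quadric, and they proved
\begin{equation}\label{eq:star}\tag{$\star$}
r+1-\qp(X)\le\py(X).
\end{equation}
For forms, this method goes back to Scheiderer.

\begin{thmintro}[\cite{Sch}]\label{thm:Sch}
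Let $n\ge4$, and assume the Iarrobino--Kanev conjecture on squares of ideals of general points. Then $\py(n,2d)\ge\bigl(\sqrt{1-n2^{1-n}}-o(1)\bigr)\Lambda$ as $d\to\infty$.
\end{thmintro}

Han, Jung and Park \cite{HJP} examined the sharpness of \eqref{eq:star}, and proved equality in codimension at most three and for curves of maximal regularity. Equality also holds for $\PP^2\times\PP^m$ \cite{BDZ}, and for ternary forms, where $\py(3,2d)=d+1$ for $d\ge2$ \cite{BDS,ZCWZN}. It fails for quartics in five variables by an example of Laplagne \cite{Lap}. For $n\ge4$ and $d\ge2$, we know of exact values only in isolated cases, such as $\py(4,4)=5$ \cite{Sch}.

This leaves the question of where $\py(n,2d)$ lies between the two bounds. Our main result says that in many variables the upper bound is the exact answer. It does not depend on any conjecture.

\begin{theorem}\label{mainthm}
There is an absolute constant $n_0$ such that the following hold for every $n\ge n_0$.
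\begin{enumerate}[\rm (1)]
\item\label{main1} For all sufficiently large $d$,
\[
\lfloor\Lambda-d^{-1000}\rfloor\le\py(n,2d)\le\lfloor\Lambda\rfloor .
\]
Moreover, some sum of squares of length $\lfloor\Lambda-d^{-1000}\rfloor$ has a unique positive semidefinite Gram matrix.
\item\label{main2} For all $d$ outside a set of density zero,
\[
\py(n,2d)=\max\left\{k\ \middle|\ \binom{k+1}{2}\le\binom{n+2d-1}{2d}\right\}.
\]
\end{enumerate}
\end{theorem}

One can take $n_0=2\cdot10^9$. We have not tried to lower this value, and the method does not reach small $n$. Some restriction is necessary, since $\Lambda(3,2d)=2d+1$. The theorem shows that \eqref{eq:star} can be far from an equality.

\begin{corollary}\label{cor:qp}
Let $n\ge n_0$ and $X_d=\nu_d(\PP^{n-1})\subset\PP^{r_d}$. Then
\[
\limsup_{d\to\infty}\frac{r_d+1-\qp(X_d)}{\py(X_d)}<1 .
\]
\end{corollary}

To prove Theorem \ref{mainthm}, we construct a positive semidefinite moment matrix whose kernel $W$ satisfies no quadratic relation and has dimension $\lfloor\Lambda-d^{-1000}\rfloor$ or more. The difficulty is that $W^2$ must fill the $N$-dimensional space of forms of degree $2d$ up to $o(\sqrt N)$ dimensions when $\Lambda$ is close to an integer. Every real zero costs at least one dimension, and projection from points uses a number of zeros comparable to $N$. So we need conditions which remove a large part of $W$ at once and cost almost nothing.

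The proof has three ingredients. First, for forms in a fixed number of variables, we find a moment matrix whose kernel has bounded dimension and generates all but boundedly many dimensions in degree $2d$. Splitting the variables into groups and taking tensor products, we can then degenerate almost all moments to the edges of a graph made of a few large complete bipartite graphs. Second, we attach linear forms in $k$ variables to the vertices of this graph so that the products along the edges span all quadrics, with almost no edge to spare. These linear forms have a short description. Third, we show that linear forms with such a description are realized by the kernel of a positive semidefinite form.

The paper is arranged in the same order. Section \ref{sec:prelim} collects the facts on kernels and degenerations that we need. The three ingredients are treated in Sections \ref{sec:bounded}, \ref{sec:graph} and \ref{sec:faces}. Theorem \ref{mainthm} and Corollary \ref{cor:qp} are proved in Section \ref{sec:main}.

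\section{Preliminaries}\label{sec:prelim}

\begin{convention}
Vector spaces are real and finite dimensional. We identify a quadratic form with its symmetric bilinear form, and we write psd for positive semidefinite.
\end{convention}

\begin{definition}
A \emph{system} on a vector space $V$ is a linear space $\cL$ of quadratic forms on $V$. A subspace $W\subset V$ is called
\begin{enumerate}[\rm (1)]
\item \emph{independent} if the restriction map $\cL\to S^2W^*$ is surjective;
\item \emph{exposed} if it is the kernel of a psd member of $\cL$;
\item a \emph{face} if there is a chain $V=U_0\supset U_1\supset\dots\supset U_j=W$ in which each $U_{i+1}$ is exposed for the restricted system $\cL|_{U_i}$.
\end{enumerate}
The \emph{Hankel system} on $V=\RR[x]_d$ consists of the forms $v\mapsto\ell(v^2)$ with $\ell\in\RR[x]_{2d}^*$. For this system, $W$ is independent if and only if the multiplication map $S^2W\to\RR[x]_{2d}$ is injective.
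\end{definition}

The following observation underlies the lower bounds in \cite{Sch,BSSV}.

\begin{lemma}\label{lem:length}
Let $h_1,\dots,h_k$ be linearly independent elements of an independent exposed subspace $W$ of the Hankel system. Then $f=\sum h_i^2$ has a unique psd Gram matrix, and its length is $k$.
\end{lemma}

\begin{proof}
Let $\ell$ expose $W$. If $f=\sum f_j^2$, then $\sum\ell(f_j^2)=\ell(f)=0$, so every $f_j$ lies in $W$. By independence, $\sum f_j\otimes f_j=\sum h_i\otimes h_i$, and this tensor has rank $k$.
\end{proof}

\begin{notrem}
Give a real weight $\omega(u)$ to each vector $u$ in a basis of $V$, and let $z_u$ be the corresponding coordinates. The monomial $z_uz_v$ has weight $\omega(u)+\omega(v)$. The \emph{initial form} of a quadratic form is its part of largest weight, and $\ini_\omega\cL$ is the span of the initial forms of the members of $\cL$. If $\rho_\tau$ multiplies each $u$ by $\tau^{\omega(u)}$, then $\cL\circ\rho_\tau\to\ini_\omega\cL$ in the Grassmannian as $\tau\to\infty$.
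\end{notrem}

For matrices supported on a graph, independence of the kernel is the strong Arnold property. The next lemma is Colin de Verdi\`ere's stability argument \cite{CdV}. See \cite{LV} for its relation to Gram matrices.

\begin{lemma}\label{lem:stable}
\begin{enumerate}[\rm (1)]
\item\label{stable1} Suppose that $\cL_\tau\to\cL$ and that $W$ is independent and exposed for $\cL$. Then for large $\tau$ there are independent exposed subspaces $W_\tau$ for $\cL_\tau$ with $W_\tau\to W$.
\item\label{stable2} Every independent face is a limit of independent exposed subspaces.
\end{enumerate}
In particular, if $\ini_\omega\cL$ has an independent face of dimension $k$, then $\cL$ has an independent exposed subspace of dimension $k$.
\end{lemma}

\begin{proof}
\eqref{stable1} Let $B$ expose $W$, and write $V=W\oplus H$. A form $B'$ near $B$ is psd with kernel of dimension $\dim W$ if and only if the Schur complement $B'_{WW}-B'_{WH}(B'_{HH})^{-1}B'_{HW}$ vanishes. The differential of this expression at $B$ is the restriction to $W$, which is surjective on $\cL$. The implicit function theorem gives solutions $B_\tau\in\cL_\tau$ with $B_\tau\to B$. Their kernels tend to $W$, and independence is an open condition.

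\eqref{stable2} Let $B$ expose the first member $U=U_1$ of the chain. By induction on the length of the chain, we may assume that $W$ is exposed for $\cL|_U$. Give weight $0$ to $U$ and weight $-1$ to a complement. The initial system contains $B$ and all members of $\cL|_U$, extended by zero. So $W$ is independent and exposed for it. Take $W_\tau$ as in \eqref{stable1} for $\cL\circ\rho_\tau$. Then $\rho_\tau W_\tau$ is independent and exposed for $\cL$. It tends to $W$, because $\rho_\tau$ tends to a projection onto $U$.
\end{proof}

\section{Exposed subspaces of bounded dimension}\label{sec:bounded}

In this section $V_a=\RR[x_0,\dots,x_m]_a$, equipped with its Hankel system. Our aim is the following theorem.

\begin{theorem}\label{thm:bounded}
Let $m\ge3$ and $\kappa\ge3^{m+1}$. There are constants $a_0$ and $C$, exposed subspaces $K_a\subset V_a$, and nonzero forms $w_a\in K_a$, such that for all $a\ge0$:
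\begin{enumerate}[\rm (1)]
\item\label{b1} $\dim K_a=1$ for $a<a_0$ and $\dim K_a=\kappa$ for $a\ge a_0$, and $\dim V_a/K_a$ is nondecreasing in $a$;
\item\label{b2} multiplication is injective on the subspace $S^2K_a+w_a\cdot V_a$ of $S^2V_a$;
\item\label{b3} $K_aV_a$ has codimension at most $C$ in $V_{2a}$.
\end{enumerate}
\end{theorem}

We identify monomials with their exponent vectors. Let $G_0$ be the graph on the monomials of degree $a$ in which $u$ is adjacent to $u+e_i-e_j$ for $i\neq j$.

\begin{lemma}\label{lem:component}
Put $b'=(m+1)b$ and $R(b)=(2b')^{m+1}$, and let $a\ge2b'$. If at most $b$ vertices are deleted from $G_0$, then all but at most $R(b)$ of the remaining vertices lie in one component.
\end{lemma}

\begin{proof}
Call an integer $c\ge0$ clean if it is not an exponent of any deleted vertex. At most $b'$ integers are not clean, so there is a clean $c_0\le b'$. If $c\le a-b'$ is clean, then the slice $\{u_j=c\}$ is connected, contains no deleted vertex, and meets $\{u_i=c_0\}$ for every $i\ne j$. Hence all these slices lie in one component. A vertex outside them has at most $2b'$ possible values for each exponent.
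\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
For $a<a_0$, take a positive definite member of the Hankel system and subtract the largest multiple of $v\mapsto v(1,0,\dots,0)^2$ that keeps it psd. The kernel is a line, \eqref{b2} is clear, and \eqref{b3} holds after enlarging $C$. The monotonicity in \eqref{b1} holds once $a_0$ is large. So we assume that $a$ is large. Implied constants depend on $m$ and $\kappa$.

\emph{Step 1: degeneration to a graph.} The Hankel system has the basis $\sum_{u+v=\gamma}z_uz_v$, where $|\gamma|=2a$. Use a small generic perturbation of the weights $-\sum_ju_j^2$. Then the initial system $\cG$ is spanned by all the $z_u^2$ and by the $z_uz_v$ for the edges $uv$ of a graph $G\supset G_0$. Every edge satisfies $\|u-v\|_\infty\le1$.

Write $(i,j,l)$ for $x_0^{a-i-j-l}x_1^ix_2^jx_3^l$. The sets
\[
T_j=\{(j,i,0),\ (i,j,1)\mid 1\le i\le\kappa\},\qquad 1\le j\le\kappa,
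\]
are disjoint, connected and pairwise adjacent in $G_0$. The space $U$ of vectors which are constant on each $T_j$ is exposed for $\cG$, by a sum of forms $(z_u-z_v)^2$. Let $\bar G$ be obtained from $G$ by contracting each $T_j$ to a vertex, called a \emph{terminal}. Then $\cG|_U$ consists of all symmetric matrices supported on the diagonal and the edges of $\bar G$.

\emph{Step 2: disjoint paths.} Let $R=R(2\kappa^2+\kappa)$. Call $u$ \emph{interior} if two of its exponents, say $u_p$ and $u_q$, exceed $R+1$, and if $\|u-v\|_\infty>R+1$ for all $v\in\bigcup T_j$. All but $O(1)$ vertices are interior. We claim that the neighbors of an interior vertex $u$ can be joined to distinct terminals by disjoint paths in $\bar G$.

Let $v$ be a neighbor of $u$. If $v_i=u_i+1$ for some $i\ne p$, choose one such $i$ and attach to $v$ the ray $\{v+t(e_i-e_p)\mid0\le t\le R\}$. Otherwise $v=u+e_p-e_i$ for some $i$, and we attach the ray $\{v+t(e_p-e_q)\mid 0\le t\le R\}$. One recovers $v$ from any point of its ray by comparing the exponents other than the $p$-th with those of $u$. So the rays are disjoint. Similarly, attach to $T_j$ the tail $\{(j,j,l)\mid2\le l\le R+2\}$.

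A set $Z$ of fewer than $\deg u\le\kappa$ vertices of $\bar G$ misses some ray, and it misses some terminal together with its tail. Delete from $G_0$ the sets $T_j$ and the nonterminal vertices of $Z$. This ray and this tail have more than $R$ vertices each, so they lie in one component by Lemma \ref{lem:component}. Thus $Z$ does not separate the neighbors of $u$ from the terminals, and the claim follows from Menger's theorem.

\emph{Step 3: a generic kernel.} Let $B\in\cG|_U$ be positive definite on the nonterminal coordinates, and put
\[
K=\{z\in U\mid (Bz)_u=0\text{ for every nonterminal }u\}.
\]
This space projects isomorphically onto the $\kappa$ terminal coordinates, and it depends rationally on $B$. The terminals are pairwise adjacent, so we may change the terminal block of $B$ to make $B$ psd with kernel $K$. Hence $K$ is a face of $\cG$.

We now argue as in \cite{LLW}. Suppose that the off-diagonal entries in the nonterminal rows of $B$ are nonzero exactly along the paths of Step 2. Then the value of $z\in K$ at each neighbor of $u$ is a nonzero multiple of its value at the corresponding terminal. So for generic $B$ and every interior $u$, the space $K$ projects onto the coordinates of the neighbors of $u$. Using a single path in the same way, we see that no coordinate vanishes identically on $K$. Fix such a $B$ with nonzero entries on all edges between nonterminal vertices, and fix $w\in K$ with no zero coordinate.

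\emph{Step 4: the two properties.} Combinations of the forms $z_u^2$ give every functional on $w\cdot V_a$. The forms $(z_u/w_u-z_v/w_v)^2$, for edges $uv$ between different $T_j$, vanish on $w\cdot V_a$ and span $S^2(K/\RR w)^*$. Therefore
\begin{equation}\label{eq:onto}
\cG\longrightarrow(S^2K+w\cdot V_a)^*\quad\text{is surjective.}
\end{equation}

Next, let $B'\in\cG|_U$ satisfy $B'K=0$. By Step 3, its row at an interior vertex $u$ is a multiple $\lambda_u$ of the row of $B$. By symmetry, $\lambda_u=\lambda_v$ for adjacent interior vertices. Lemma \ref{lem:component} now gives $\lambda$ such that $B'-\lambda B$ has only $O(1)$ nonzero rows. As the kernel of $\cG\to\cG|_U$ has dimension $O(1)$, we obtain
\begin{equation}\label{eq:stress}
\dim\{B'\in\cG\mid B'(K,V_a)=0\}=O(1).
\end{equation}
Both \eqref{eq:onto} and the bound \eqref{eq:stress} persist under small perturbations of $(\cG,K,w)$ and under changes of basis. By Lemma \ref{lem:stable}, they hold for an exposed subspace of the Hankel system. There they are the dual forms of \eqref{b2} and \eqref{b3}.
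\end{proof}

\section{Spanning quadrics along a graph}\label{sec:graph}

In this section we attach linear forms $y_u$ to the vertices of a graph so that the products along the edges span all quadrics. It is essential that the forms are chosen in a small number of large blocks.

A \emph{cube} is a set identified with some $\{0,1\}^j$, and a \emph{subcube} is obtained by fixing some of the bits. We order a cube by reading its elements as binary numbers. We shall use two facts repeatedly. Every interval is a disjoint union of $O(j)$ subcubes. Consecutive intervals starting at $0$, whose lengths are nonincreasing powers of two, are subcubes.

\begin{definition}
Let $k\le2^\beta$, let $s_0,\dots,s_{k-1}$ be the coordinates on $\RR^k$, and put $s_j=0$ for $j\ge k$. A \emph{wiring} of a cube $Z$ is an injection $\sigma\colon Z\to\{0,1\}^\beta$ which copies the bits of $Z$ to distinct places and fills the other places with constants. We use the same name for the linear map $\RR^k\to\RR^Z$ with coordinates $s_{\sigma(u)}$. A subset $\cF_Z\subset\Hom(\RR^k,\RR^Z)$ is \emph{admissible} if it is the image of an affine space under a polynomial map and contains all wirings.
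\end{definition}

\begin{definition}
A graph $\Gamma$ has \emph{type} $(p,D,\Delta)$ if its vertex set is a disjoint union of $p$ cubes of size at most $\Delta$, called \emph{clusters}, with the following properties. There is no edge or loop inside a cluster, two clusters are joined completely or not at all, and each cluster is joined to at most $D$ others.

Let $h=2^L$, and let $q$ be divisible by $4$. A \emph{$(q,h)$-reservoir} in $\Gamma$ consists, for each \emph{level} $l=0,\dots,L$, of $q$ pairs of clusters $(X,Y)$ such that $|X|=h$, $|Y|=2^l$, and $X$ is joined to $Y$ and to no other cluster. Distinct pairs are required to be at distance at least three.
\end{definition}

\begin{theorem}\label{thm:span}
Consider a sequence of graphs $\Gamma$ of type $(p,D,\Delta)$, each with a $(q,h)$-reservoir, and integers $p\le k\le2^\beta$. Put $\mu=qh^2/k$. Suppose that $h\to\infty$, $D^2\Delta=o(\mu)$, $\mu=o(k)$, and
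\[
\binom{k+1}{2}+h\le|E(\Gamma)|\le\binom{k+1}{2}+k\Delta .
\]
Let an admissible set $\cF_Z$ be given for every subcube $Z$ of a cluster. Then, far enough in the sequence, there are a partition of the clusters into a total of $O(p^2\beta^4)$ subcubes $Z$ and maps $(y_u)_{u\in Z}\in\cF_Z$ such that the products $y_uy_v$, $uv\in E(\Gamma)$, span all quadratic forms on $\RR^k$.
\end{theorem}

We call $0,\dots,k-1$ the \emph{rows}. Row $j$ is responsible for the monomials $s_js_0,\dots,s_js_j$, and we call $j+1$ its \emph{capacity}. The theorem rests on the following packing lemma.

\begin{lemma}\label{lem:pack}
Under the above hypotheses, we can cut the clusters into $O(p^2\beta^4)$ subcubes, called pieces, cut the rows into intervals, called batches, and place some of the pieces by wirings, each into one batch, so that the following holds. For every row $j$ there is a union of pieces $N_j$ with $|N_j|=j+1$, such that every vertex of $N_j$ is adjacent to a vertex placed in row $j$, and is itself either unplaced or placed in a lower batch.
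\end{lemma}

\begin{proof}
\emph{Step 1: the clusters outside the reservoir.} Divide the reservoir into four groups, each with $q/4$ pairs of every level. Color the other clusters with $O(D^2)$ colors, so that clusters of one color are at distance at least three from each other, and all reservoir clusters joined to a given color belong to one group. Order the colors. The \emph{forward neighbors} of a colored cluster are its neighboring vertices of later color or in the reservoir. Their number is its \emph{width}, which is at most $D\Delta$. The sum of size times width over the colored clusters is
\[
E_0=|E(\Gamma)|-qh(2h-1).
\]

Let $J$ be the set of the $\lceil3\mu/2\rceil$ highest rows, and leave it empty for now. Below $J$ we work downwards, one color after another, by the shelf algorithm of \cite{CGJT}. List the clusters of the current color by decreasing size. Open a shelf of consecutive rows whose height is the size of the first unplaced cluster. Put clusters on it in order, each on an interval of rows with one vertex per row, as long as the total width does not exceed the least capacity $c$ in the shelf. Then open the next shelf.

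Suppose that a shelf has height $t$, and that the next cluster of the same color has size $t'$, with $t'=0$ if there is none. The unused capacity of the shelf is at most
\[
t(c+\Delta)-t'(c-D\Delta)\le(t-t')k+t(D+1)\Delta .
\]
So the total unused capacity of the shelves is $O(D^2k\Delta)$. At every stage, the rows below the completed shelves therefore have total capacity at least
\[
\binom{k+1}{2}-k|J|-E_0-O(D^2k\Delta)\ge\bigl(\tfrac12-o(1)\bigr)k\mu .
\]
Thus at least $\mu/3$ rows remain, and the next shelf can always be opened. The batches are $J$, the rows used for each color, and the rows left at the end.

In each row, the placed vertices have disjoint sets of forward neighbors. Let $\delta_j\ge0$ be $j+1$ minus the number of these forward neighbors in row $j$. Say that row $j$ \emph{bars} a reservoir pair $(X,Y)$ if it contains a neighbor of $Y$. Each row bars at most $q/4$ pairs of each level, and each pair is barred by at most $D\Delta$ rows. The batches split into $O(p)$ intervals on which $\delta_j-j$ and the set of barred pairs are constant.

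\emph{Step 2: the number of reservoir vertices in each row.} We choose integers $n_{l,j}\ge0$ with
\[
\sum_l2^ln_{l,j}=\delta_j,\qquad \sum_jn_{l,j}\le qh,\qquad n_{l,j}\le k/h .
\]
Suppose that they are chosen below the level $l<L$, and that $\delta_j^{(l)}=\delta_j-\sum_{i<l}2^in_{i,j}$ is divisible by $2^l$. Let $n_{l,j}=\varepsilon_j+2e_j$, where $\varepsilon_j\in\{0,1\}$ is the parity of $\delta_j^{(l)}/2^l$. Here $e_j=0$ outside $J$, while on $J$ the integers $e_j\ge0$ are monotone and differ by at most one. Since $qh\ge k$, we can arrange that $\sum_jn_{l,j}\in\{qh-1,qh\}$.

We have $n_{l,j}\le2k/(3h)+3$. So a row in $J$ loses at most $2k/3+3h$ in total, and all $\delta_j^{(l)}$ stay nonnegative. Finally put $n_{L,j}=\delta_j^{(L)}/h$. Then
\[
h\sum_jn_{L,j}\le\binom{k+1}{2}-E_0-(qh-1)(h-1)\le qh^2,
\]
as required.

By induction, $\delta_j^{(l)}=2^l\lfloor(j+c)/2^l\rfloor$, where $c$ is constant on each of $O(p)$ intervals. For $l<L$, the parity $\varepsilon_j$ is then determined by whether $j$ lies in a given cyclic interval modulo $2^{l+1}$. For $l=L$, the function $n_{L,j}$ is constant on $O(p)$ intervals, since $k/h\le q\le p$. So for each level the batches split into $O(p\beta^2)$ subcubes, called \emph{blocks}, on which $n_{l,j}$ and the set of barred pairs are constant.

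\emph{Step 3: the choice of reservoir pairs.} Fix $l$. We claim that each row $j$ can be assigned $n_{l,j}$ distinct unbarred pairs of level $l$, with each pair used at most $h$ times. Take a largest partial assignment, and suppose that row $j$ is short. Then some pair $\pi$ is used fewer than $h$ times. As $k/h=o(q)$, at least $q/2$ pairs are neither barred nor used by row $j$. By maximality they are all used $h$ times, which accounts for at least $qh/2$ assignments. The rows which bar or use $\pi$ account for at most $(D\Delta+h)k/h=o(qh)$ assignments. So some other row can take $\pi$ and pass one of its pairs to row $j$, a contradiction.

We now simplify the assignment by the argument of Eisenbrand and Shmonin \cite{ES}. Record the block of a row and the pairs assigned to it as a $0$--$1$ vector of length $\nu=O(p\beta^2)$. Choose an assignment for which the number $t$ of distinct vectors is least. If $2^t>(t+1)^\nu$, then two disjoint nonempty sets of these vectors have the same sum. Exchanging one set for the other, as often as possible, would remove a vector. Hence $t=O(p\beta^3)$.

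After permuting the rows within each block, each vector occupies an interval of its block. The rows using a pair $(X,Y)$ then form $O(p\beta^4)$ disjoint subcubes of total size at most $h$. Cut subcubes of the same sizes from $X$, and place them in these rows by wirings. The rest of $X$ forms $O(\beta)$ unplaced pieces, and $Y$ is an unplaced piece. In the same way, each colored cluster is placed on its interval in $O(\beta)$ pieces.

Let $N_j$ consist of the forward neighbors of the colored vertices in row $j$, together with the clusters $Y$ of all pairs assigned to row $j$. This union is disjoint, so $|N_j|=j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:span}]
Let $Q_j$ be the set of products $y_uy_v$, where $u$ is placed in row $j$ and $v\in N_j$ is adjacent to $u$. We show by induction on the batches, from below, that if a batch ends with row $j$, then for some choice of the maps the set $Q_0\cup\dots\cup Q_j$ spans the quadrics after restriction to $\RR^{j+1}$.

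Consider the next batch. The inductive hypothesis is a nonempty Zariski open condition on the parameters of the pieces not placed in this batch. For each row $j$ of the batch, so is the condition that the forms $y_v$, $v\in N_j$, restrict to a basis of the linear forms on $\RR^{j+1}$. Indeed, the pieces of $N_j$, taken by decreasing size, can be wired onto $\{0,\dots,j\}$.

Choose these parameters generically, and give the pieces placed in the batch their wirings. Then for each row $j$ of the batch, the restriction of $Q_j$ to $\RR^{j+1}$ spans $s_j\langle s_0,\dots,s_j\rangle$. This is the kernel of the restriction of quadrics from $\RR^{j+1}$ to $\RR^j$. So the assertion follows one row at a time.
\end{proof}

\section{Faces of a product degeneration}\label{sec:faces}

From now on, $n\ge2\cdot10^9$ is fixed, $d$ is large, and implied constants depend on $n$. Put
\[
g=10^4,\qquad m=\lfloor n/g\rfloor-1>12g .
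\]
Split the variables into $g$ groups, the $i$-th having $m_i+1$ variables, where $m+1\ge m_1\ge\dots\ge m_g\ge m$. We call $1,\dots,g$ the \emph{positions}. Let $V_{i,a}$ be the space of forms of degree $a$ in the $i$-th group. A \emph{cell} is a vector $\alpha\in\mathbb{Z}_{\ge0}^g$ with $|\alpha|=d$. Then
\[
V=\RR[x]_d=\bigoplus_\alpha V_{1,\alpha_1}\otimes\dots\otimes V_{g,\alpha_g}.
\]
A position $i$ is \emph{large} in $\alpha$ if $\alpha_i\ge d^{1/4}$.

\begin{notrem}\label{not:atoms}
Let $\chi$ be an integer depending only on $g$, which will be specified in the proof of Theorem \ref{thm:face}. Apply Theorem \ref{thm:bounded} to each group, with $\kappa=\max\{3^{m+2},2^g\chi+1\}$.
\begin{enumerate}[\rm (1)]
\item Choose a basis of $K_{i,a}$ containing the form $w_a$. Its elements are the \emph{labels}, and $w_a$ is the \emph{standard label}. Choose a complement $H_{i,a}$ of $K_{i,a}$. The form exposing $K_{i,a}$ is an inner product on $H_{i,a}$, and we fix an ordered orthonormal basis. Products of these basis vectors form a basis of $V$, whose elements we call \emph{words}.
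\item For a cell $\alpha$ and a set $P$ of positions, put $H_{\alpha,P}=\bigotimes_{i\in P}H_{i,\alpha_i}$. An \emph{atom} $A$ with cell $\alpha$ and \emph{pattern} $P$ is the copy of $H_{\alpha,P}$ in $V$ obtained by choosing a label at each position outside $P$. The space $V$ is the direct sum of the atoms, and we write $z_A$ for the component of $z\in V$ in $A$. Each cell has at most $(\kappa+1)^g$ atoms.
\item Give a basis vector $u$ of $V_{i,a}$ the weight $-10a^2+\omega_0(u)$. Here $\omega_0=0$ on $H_{i,a}$. On the labels, $\omega_0$ takes distinct values in $(1,2)$, which decrease as the degree increases, and which are largest at the standard label within each degree. The weight of a word is the sum of the weights of its factors. Let $\cL$ be the initial system of the Hankel system on $V$.
\item For $c\le2d$, let $\cM_{i,c}$ be the space of forms $(u,v)\mapsto\ell(uv)$ on $\bigoplus_{a\le d}V_{i,a}$, where $\ell\in V_{i,c}^*$ is extended by zero to the other degrees. Let $\cL_{i,c}$ be its initial system. Its members pair only the degrees $\lfloor c/2\rfloor$ and $\lceil c/2\rceil$. If $|\gamma|=2d$, then a tensor product of members of the $\cM_{i,\gamma_i}$ restricts to a Hankel form on $V$. Taking initial forms, we obtain
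\begin{equation}\label{eq:product}
(B_1\otimes\dots\otimes B_g)|_V\in\cL\qquad\text{for all }B_i\in\cL_{i,\gamma_i}.
\end{equation}
\end{enumerate}
\end{notrem}

For basis vectors $u,v$, write $[u,v]$ for the symmetric matrix unit supported on $(u,v)$ and $(v,u)$. For a label $w$, we extend $[w,\xi]$ linearly to all $\xi\in H_{i,a}$.

\begin{lemma}\label{lem:forms}
The system $\cL_{i,2a}$ contains the inner product of $H_{i,a}$, the forms $[w,w']$ for all labels $w,w'$ of degree $a$, and the forms $[w_a,\xi]$ for all $\xi\in H_{i,a}$. The system $\cL_{i,2a+1}$ contains $[w_a,w_{a+1}]$. In particular, $\|z_A\|^2\in\cL$ for every atom $A$.
\end{lemma}

\begin{proof}
The first form comes from the functional exposing $K_{i,a}$. By Theorem \ref{thm:bounded}\,\eqref{b2}, we may prescribe $\ell$ freely on the products of two labels and on $w_aH_{i,a}$. Pairs of labels are the heaviest pairs, and the pairs $(w_a,\xi)$ come next. This gives the other forms in $\cL_{i,2a}$. In degree $2a+1$, the unique heaviest pair is $(w_a,w_{a+1})$. The last assertion follows from \eqref{eq:product}.
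\end{proof}

\begin{definition}\label{def:available}
\begin{enumerate}[\rm (1)]
\item For a label $w\in K_{i,a}$, put $H_w=\{\xi\in H_{i,a}\mid[w,\xi]\in\cL_{i,2a}\}$. We call $w$ \emph{rich} if $\dim H_w\ge(\kappa+1)^g$. Standard labels at large positions are rich.
\item In each $K_{i,a}$ of dimension $\kappa$, choose distinct nonstandard labels $f_{P,j}$, called \emph{flags}, for all sets $P$ of positions and all $1\le j\le\chi$. An atom with pattern $P'$ is \emph{marked} if one of its labels is a flag $f_{P,j}$ with $|P\triangle P'|\le90$.
\item An atom is \emph{available} if it is not marked and has rich labels in at least $100$ large positions.
\item Fix a cell $\alpha^0$ with all entries at least $\lfloor d/g\rfloor$. Put $b_i=\lfloor\log_2\dim H_{i,\alpha_i^0}\rfloor$, $b=\min b_i$, and $\beta=3gb/4$. A \emph{box} is a set of words $Z=Z_1\times\dots\times Z_g$ in one atom, where $Z_i$ is a cube of size at most $2^{b_i}$. We regard $Z$ as a cube by concatenating bits, so its subcubes are again boxes.
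\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:face}
Let $k\le2^\beta$. For each box $Z$ in an available atom there is an admissible set $\cF_Z$, with the following properties.
\begin{enumerate}[\rm (1)]
\item\label{f1} For any functions $\lambda_i\colon Z_i\to\RR$, the set $\cF_Z$ is stable under multiplying each coordinate $y_u$ by $\prod_i\lambda_i(u_i)$.
\item\label{f2} Take at most $d^{3g}$ disjoint boxes $Z$ in available atoms. Let $\Phi\colon\RR^k\to V$ be a linear map whose coordinates on each $Z$ form a member of $\cF_Z$, and whose other coordinates vanish. Then there is a linear map $\Psi\colon\RR^k\to V$ such that, for every $\lambda\in\RR$, the image of $\Psi+\lambda\Phi$ is a face of $\cL$ of dimension $k$.
\end{enumerate}
\end{theorem}

We compute $\Phi$ by a tree of linear maps, each acting on few positions, and we store the intermediate results in marked atoms. The idea of encoding a computation in the kernel of a psd form is borrowed from the Feynman--Kitaev construction \cite{KSV}.

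\begin{proof}
\emph{Step 1: the sets $\cF_Z$.} Call $H_{i,\alpha^0_i}$ the $i$-th register, and index its first $2^{b_i}$ basis vectors by bit strings. Let $P^0=\{1,\dots,3g/4\}$. Using $b$ bits in each register, we regard $\RR^k\subset\RR^{\{0,1\}^\beta}$ as a coordinate subspace of $H_{\alpha^0,P^0}$.

Let $R$ be a set of $100$ positions, with complement $R^c$. Define $\iota_R\colon\RR^k\to H_{\alpha^0,R^c}$ by moving the contents of the registers in $P^0\cap R$ to unused registers outside $R$, and filling the remaining registers with their first basis vector. For every available atom, fix a set $R$ of $100$ large positions with rich labels. If $P$ is its pattern, we call $(P,R)$ its \emph{kind}.

Let $Z$ be a box in an atom of kind $(P,R)$. For $i\notin R$, identify $Z_i$ with the first $|Z_i|$ basis vectors of the $i$-th register. For $i\in R$, the set $Z_i$ is a single label. We obtain a coordinate projection $\pi_Z\colon H_{\alpha^0,R^c}\to\RR^Z$. Let $\cF_Z$ consist of the maps
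\[
\pi_Z\circ\Bigl(\prod_{i<j}G_{ij}\Bigr)\circ\iota_R ,
\]
where $i,j\notin R$, each $G_{ij}$ is an arbitrary endomorphism of the tensor product of the registers $i$ and $j$, and the factors are applied in lexicographic order. Maps on single registers can be absorbed in the $G_{ij}$, which gives \eqref{f1}.

Every permutation of the bit places is such a product: let $G_{ij}$ put in place all bits destined for register $i$ that currently lie in register $i$ or $j$, and let the last factor also arrange the last register. A wiring is obtained from such a permutation by flipping some bits and applying $\pi_Z$. So $\cF_Z$ is admissible.

\emph{Step 2: a tree of moves.} A \emph{move} is a map $M\otimes\id\colon H_{\alpha,P}\to H_{\alpha',P'}$ of the following form. There is a set $S\supset P\triangle P'$ of at most three positions, the difference $\alpha'-\alpha$ is zero or $e_i-e_j$ with $i,j\in S$, the map $M\colon H_{\alpha,P\cap S}\to H_{\alpha',P'\cap S}$ is arbitrary, and at least $91$ large positions lie outside $P\cup S$.

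We build a rooted tree whose nodes carry spaces $H_{\alpha,P}$ and whose edges carry moves. The root carries $H_{\alpha^0,P^0}$, and a vector at the root determines a \emph{value} at every node.

The basis vectors at the root which lie outside $\RR^k$ form a union of at most $2g$ product sets. The projection onto each product set is a chain of at most $g$ moves. Attach these chains to the root, and call their ends \emph{null nodes}. A vector at the root lies in $\RR^k$ if and only if its values at all null nodes vanish.

For each kind $(P,R)$ we attach a further branch. Put $i_R=\min R$. Assign to the given boxes $Z$ of this kind distinct basis vectors $e_Z$ at position $i_R$, among the first $d^{3g}$. These exist in every cell in which $i_R$ is large, because $m/4>3g$. The branch has three parts.
\begin{enumerate}[\rm (a)]
\item In the cell $\alpha^0$, compute $s\mapsto\sum_Ze_Z\otimes\iota_Rs$. For each $i<j$, apply the factor $G_{ij}$ belonging to $Z$ on the summand of $e_Z$. This is one move, on the positions $i_R,i,j$. Then remove each register in $R^c\setminus P$ by reading its first coordinate. The pattern is now $P\cup\{i_R\}$.
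\item Spread the result to every cell $\alpha$ in which all positions of $R$ are large. For $\alpha\ne\alpha^0$, take as its parent a cell $\alpha+e_i-e_j$ with $\alpha_i<\alpha_i^0$ and $\alpha_j>\alpha_j^0$. At those of the positions $i,j$ which lie in the pattern, the move sends each basis vector to the one with the same index, or to zero if there is none. Along the path from $\alpha^0$ to $\alpha$, every entry changes monotonically. So by Theorem \ref{thm:bounded}\,\eqref{b1}, no coordinate belonging to a box in the cell $\alpha$ is lost.
\item In each such cell $\alpha$, use one move for each $i\in P$ to send the first $|Z_i|$ basis vectors to $Z_i$, and the others to zero, on the summand of $e_Z$. Here $Z$ runs over the boxes in this cell, and the other summands are discarded. For the available atoms $A$ of this kind and cell, choose orthonormal vectors $\xi_A\in H_{w(A)}$, where $w(A)$ is the label of $A$ at $i_R$. This is possible because these labels are rich. Finally, send $e_Z$ to $\xi_A$ if $Z\subset A$, and to zero if $Z$ lies in another cell.
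\end{enumerate}
We call the last node in (c) an \emph{output node}. For $s\in\RR^k$, its value is
\begin{equation}\label{eq:output}
\sum_A\xi_A\otimes\Phi(s)_A .
\end{equation}

\emph{Step 3: subdividing the moves.} Since $5m/4>m+1$, the tensor product of the spaces $H_{i,\alpha_i}$ at five large positions has larger dimension than any single one. Given a move, choose among its $91$ spare large positions disjoint sets $T$ and $T'$ of sizes $15$ and $75$, and one further position $i_0$. Put $Q=P\setminus S$, and choose an isometric embedding $\varphi\colon H_{\alpha,P\cap S}\to H_{\alpha,T}$. Replace the move by the path
\[
H_{\alpha,P}\xrightarrow{\id}H_{\alpha,P}\xrightarrow{\varphi}H_{\alpha,Q\cup T}\xrightarrow{\id}H_{\alpha',Q\cup T}\xrightarrow{M\varphi^*}H_{\alpha',P'}\xrightarrow{\id}H_{\alpha',P'},
\]
where all maps are the identity on $Q$. To the fourth node attach a leaf $H_{\alpha',Q\cup T'}$, by a map $M'\colon H_{\alpha',T}\to H_{\alpha',T'}$ for which $\varphi M^*M\varphi^*+M'^*M'$ is a scalar. The new tree has the following properties.
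\begin{enumerate}[\rm (i)]
\item Along an edge, either the cell is fixed, the patterns $P_1,P_2$ satisfy $|P_1\triangle P_2|\le90$, and the map is the identity on $P_1\cap P_2$; or the cell changes at two positions outside the common pattern, and the map is the identity.
\item At each node, the sum of $M_e^*M_e$ over the maps $M_e$ to its children is a scalar.
\item Each node has a large position which lies outside its pattern and the patterns of its neighbors, and at which their cells all agree. For a new node take $i_0$, and for an old node take any large position outside its pattern.
\end{enumerate}
The number of nodes in a cell is bounded in terms of $g$ alone. So we can choose $\chi=\chi(g)$ and give each node an index $j\le\chi$, in such a way that distinct nodes have distinct indices whenever their cells are equal or differ by some $e_i-e_{i'}$.

\emph{Step 4: the face.} To a node with cell $\alpha$, pattern $P$ and index $j$, assign the atom with this cell and pattern which has the flag $f_{P,j}$ at the position given by (iii), and standard labels elsewhere. These \emph{node atoms} are distinct and marked. Let $U$ be the sum of the node atoms and the available atoms. It is exposed by the sum of $\|z_A\|^2$ over all other atoms.

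We claim that $\langle M_ez_A,z_{A'}\rangle\in\cL|_U$ for every edge $e$ from $A$ to $A'$. By linearity, we may assume that $M_e$ is a matrix unit tensored with the identity. In \eqref{eq:product}, take the inner product at the positions in both patterns, the appropriate $[w_a,\xi]$ at the positions in exactly one pattern, and $[w,w']$ at the others, where $w,w'$ are the labels of $A,A'$. This is allowed by Lemma \ref{lem:forms}, (i) and (iii).

The resulting form is $2\langle M_ez_A,z_{A'}\rangle$, plus terms pairing two other atoms obtained from $A$ and $A'$ by exchanging their entries at some positions. One of these two atoms carries the flag of $A$. Its pattern is within distance $90$ of that of $A$, so it is marked. Its cell is that of $A$ or $A'$, so by the choice of indices it is not a node atom. Hence the extra terms vanish on $U$, and the claim follows.

The same argument, with $[w(A),\xi_A]$ at the position $i_R$, shows that $\langle z_O,\xi_A\otimes z_A\rangle\in\cL|_U$ for every output node $O$ and every available atom $A$ belonging to it. By (ii) and the orthonormality of the $\xi_A$, the psd form
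\[
\sum_{e\colon A\to A'}\|z_{A'}-M_ez_A\|^2+\sum_{A\text{ null}}\|z_A\|^2+\sum_O\Bigl\|\lambda z_O-\sum_A\xi_A\otimes z_A\Bigr\|^2
\]
therefore lies in $\cL|_U$. The first two sums vanish exactly when the root component is some $s\in\RR^k$ and each node atom carries the value of $s$. Let $\Psi(s)$ be this vector in the sum of the node atoms. By \eqref{eq:output}, the last sum then vanishes exactly when $z_A=\lambda\Phi(s)_A$ for every available atom $A$. So the kernel is the image of the injective map $\Psi+\lambda\Phi$.
\end{proof}

\section{The main theorem}\label{sec:main}

It remains to find a graph in $\cL$ to which Theorem \ref{thm:span} applies. Give a second, generic weight $\eta(u)$ to each basis vector of each $V_{i,a}$, and extend it additively to words. Then $\ini_\eta\cL_{i,c}$ has a basis consisting of $\dim V_{i,c}$ matrix units $[u,v]$. We call these pairs $\{u,v\}$ the \emph{links} of degree $c$. A link is \emph{regular} if it joins a rich label of degree $\lfloor c/2\rfloor$ to a basis vector of $H_{i,\lceil c/2\rceil}$.

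\begin{lemma}\label{lem:regular}
For each $i$ and $c$, only $O(1)$ links are not regular.
\end{lemma}

\begin{proof}
Put $a=\lfloor c/2\rfloor$. The system $\cL_{i,c}$ is graded by the weights of Notation and Remark \ref{not:atoms}. Its part of a given weight is dual to the span of the products of at least that weight, modulo the products of larger weight. The dimension of this part is the number of links of that weight.

Pairs containing a label of degree $a$ are heavier than all other pairs. So the number of links containing no such label is the codimension of $K_{i,a}V_{i,c-a}$, which is $O(1)$ by Theorem \ref{thm:bounded}\,\eqref{b3}. There are $O(1)$ links between two labels.

Finally, let $w$ be a label of degree $a$ which is not rich. Let $I$ be the ideal generated by the heavier labels of degree $a$, and let $I'=I+(w)$. The number of links from $w$ to $H_{i,c-a}$ is at most $\dim(I'/I)_c$. We have $\dim(I'/I)_{2a}\le\dim H_w+\kappa^2=O(1)$, and $\dim(I'/I)_{2a+1}\le(m+2)\dim(I'/I)_{2a}$.
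\end{proof}

We divide the basis of each $V_{i,a}$ into $O(\log d)$ \emph{parts}. Each label, and each end of a link which is not regular, is a part by itself. The other vectors fall into $O(1)$ sets according to the labels to which they are linked. We cut these sets into cubes of size at most $2^{b_i}$. For a small constant $\varepsilon>0$, we can do this so that, when $a\ge d/(2g)$, every power of two up to $\varepsilon d^{m_i}$ is the size of a part in $H_{i,a}$. Whether two vectors are linked depends only on their parts.

A \emph{cluster} is a product of parts which lies in an available atom and in which at most $g/2$ parts have more than one element. Thus every cluster is a box.

A \emph{class} is a choice of one link at each position, with total degree $2d$. There are exactly $N$ classes. A \emph{diagonal} of a class is a pair of words $\{u,v\}$ such that $\{u_i,v_i\}$ is the chosen link for every $i$. By \eqref{eq:product}, for each class $e$ the form
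\[
F_e=\sum z_uz_v,
\]
summed over its ordered diagonals, is the $\eta$-initial form of a member of $\cL$. A position is \emph{useful} for a class if its link is regular and has degree $c$ with $\lfloor c/2\rfloor\ge d^{1/4}$. A class is \emph{good} if it has at least $g/4$ useful positions. Let $P_{\rm odd}$ and $P_{\rm even}$ be the sets of odd and of even positions.

\begin{lemma}\label{lem:good}
\begin{enumerate}[\rm (1)]
\item\label{good1} The number of classes which are not good is $O(\Lambda d^{-g})$.
\item\label{good2} Every good class has a diagonal whose two words lie in clusters with patterns other than $P_{\rm odd}$ and $P_{\rm even}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{good1} There are $O(d^{g-1})$ choices for the degrees of the links. In a given degree there are $O(d^{m+1})$ links, and by Lemma \ref{lem:regular} only $O(d^{(m+1)/4})$ of them fail to make the position useful. So the number in question is $O(d^{g-1+7g(m+1)/16})$. On the other hand, $\Lambda\asymp d^{(n-1)/2}$ and $n\ge g(m+1)$.

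\eqref{good2} Name a lower and an upper end of each link. For a link of odd degree, the lower end is the one of smaller degree. For a regular link, it is the label. In the other cases the choice is arbitrary.

The number of links of odd degree is even, and so is $g$. So we can match the positions in pairs whose links have degrees of equal parity, in such a way that at least $g/8-1$ pairs consist of useful positions. In each pair, give $u$ the lower end at one position and the upper end at the other, and give $v$ the remaining ends. Then $\{u,v\}$ is a diagonal. Each word has rich labels in at least $g/8-1\ge100$ large positions. Parts with more than one element occur only at its $g/2$ upper ends.

Varying the choices in the useful pairs gives at least $2^{g/8-1}$ choices of $(u,v)$, with distinct patterns for $u$ and distinct patterns for $v$. At most $2g$ flags occur among the ends of the links, and each of them marks at most $(g+1)^{90}$ patterns. Since $2^{g/8-1}>4g(g+1)^{90}+4$, some choice has the required properties.
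\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The upper bound is Theorem \ref{thm:CLR}. For the lower bound, put $M=\sum m_i=n-g$, so that $\Lambda\asymp d^{(M+g-1)/2}$. The sum of any $g/2$ of the $m_i$ is at most $M/2+g/4$. So the largest size $\Delta$ of a cluster and the number $p$ of clusters satisfy
\[
\Delta=O(\Lambda d^{1/2-g/4}),\qquad p=O(d^{g-1}\log^gd).
\]
Let $h=2^L$ be the product, over the even positions $i$, of the largest power of two not exceeding $\varepsilon d^{m_i}$. The sum of the $m_i$ over these positions lies between $(M-1)/2$ and $M/2$. Hence $h=O(\Lambda d^{(1-g)/2})$ and $\Lambda=O(hd^{g/2})$.

Let $k$ be the largest integer such that $\binom{k+1}{2}+h$ is at most the number of good classes. For $k'=\lfloor\Lambda-d^{-1000}\rfloor$ we have $\binom{k'+1}{2}\le N-\Lambda d^{-1000}$. So Lemma \ref{lem:good}\,\eqref{good1} gives
\[
\lfloor\Lambda-d^{-1000}\rfloor\le k\le\Lambda .
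\]
Note that $p\le k\le2^\beta$, since $2^\beta\asymp d^{3gm/4}$.

\emph{The reservoir.} Choose a multiple $q$ of $4$ such that $\mu=qh^2/k\asymp kd^{-g/8}$. Then $q(L+1)=O(d^{7g/8}\log d)=o(d^{g-1})$. So we can choose $q$ cells for each level $l=0,\dots,L$, all with entries at least $d/(2g)$, and at pairwise distance at least three in the maximum norm. In each cell of level $l$, choose a cluster $X$ of size $h$ with pattern $P_{\rm odd}$ and a cluster $Y$ of size $2^l$ with pattern $P_{\rm even}$, both having only standard labels.

\emph{The graph.} Give the weight $\theta=3$ to each $Y$, the weight $\theta=-2$ to each $X$, and the weight $\theta=0$ to all other clusters. Perturb these weights slightly and generically. For each good class, consider the diagonals whose two words lie in clusters. They exist by Lemma \ref{lem:good}\,\eqref{good2}, and different ones lie in different pairs of clusters. Let $\Gamma$ be the graph on the union of the clusters which has, for each good class, the heaviest such diagonal as an edge.

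The number of edges is the number of good classes. Adjacency of two words depends only on their clusters, there is no edge inside a cluster, and the cells of adjacent words differ by at most one in each entry. So $\Gamma$ has type $(p,D,\Delta)$ with $D=O(\log^gd)$.

By Lemma \ref{lem:good}\,\eqref{good2}, every edge has weight greater than $-1$. Therefore a chosen cluster $X$ can be joined only to the cluster $Y$ in its cell. Conversely, by Lemma \ref{lem:forms}, any $u\in X$ and $v\in Y$ form a diagonal of a good class. It has weight about $1$, while the other diagonals of this class lying in clusters have weight about $0$. So $X$ is joined to $Y$, and the pairs $(X,Y)$ form a $(q,h)$-reservoir.

\emph{The independent face.} All hypotheses of Theorem \ref{thm:span} hold. Apply it with the sets $\cF_Z$ of Theorem \ref{thm:face}. We obtain $O(p^2\beta^4)\le d^{3g}$ boxes, and linear forms $y_u$ whose products along the edges span the quadrics on $\RR^k$. Put $y_u=0$ for the words outside the clusters.

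Replace $y_u$ by $\tau^{\theta(u)}y_u$. As $\tau\to\infty$, a multiple of $F_e(y)$ tends to the product along the edge of the good class $e$. So for a fixed large $\tau$, the forms $F_e(y)$ span the quadrics. Next replace $y_u$ by $\tau'^{\,\eta(u)}y_u$ with $\tau'$ large. As each $F_e$ is an $\eta$-initial form of a member of $\cL$, the resulting map $\Phi\colon\RR^k\to V$ has the property that the forms $B\circ\Phi$, $B\in\cL$, are all the quadrics on $\RR^k$.

By Theorem \ref{thm:face}\,\eqref{f1}, the two rescalings preserve the sets $\cF_Z$. So Theorem \ref{thm:face}\,\eqref{f2} applies to $\Phi$. For large $\lambda$, the image of $\Phi+\lambda^{-1}\Psi$ is an independent face of $\cL$ of dimension $k$. By Lemma \ref{lem:stable}, the Hankel system has an independent exposed subspace of dimension $k$. Now \eqref{main1} follows from Lemma \ref{lem:length}.

To prove \eqref{main2}, it suffices to show that $\Lambda(n,2d)$ is uniformly distributed modulo $1$ as $d$ varies. Boshernitzan's theorem \cite{Bos} states that if $f$ lies in a Hardy field and has polynomial growth, then the sequence $f(d)$ is uniformly distributed modulo $1$ if and only if $|f(x)-Q(x)|/\log x\to\infty$ for every $Q\in\mathbb{Q}[x]$. The function $\Lambda$ is algebraic, so it lies in a Hardy field, and
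\[
\Lambda\sim\sqrt{2^n/(n-1)!}\;d^{(n-1)/2}.
\]
The constant is irrational, because by Bertrand's postulate some odd prime divides $(n-1)!$ exactly once. So the leading term cannot be cancelled by any $Q\in\mathbb{Q}[x]$, and the criterion is satisfied.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qp}]
Put $t=r_d+1-\qp(X_d)$, and take $\qp(X_d)$ linearly independent points realizing the quadratic persistence. The complex forms of degree $d$ vanishing at these points form a space of dimension $t$ with no quadratic relation. Their products vanish at the same points, which impose independent conditions in degree $2d$. Hence
\[
\binom{t+1}{2}\le N-(r_d+1-t).
\]
Since $(r_d+1)/N\to2^{1-n}$, we get $\limsup t/\Lambda\le\sqrt{1-2^{1-n}}$. On the other hand, $\py(X_d)/\Lambda\to1$ by Theorem \ref{mainthm}.
\end{proof}

\begin{remark}
For fixed $n$ and large $d$, the lengths which occur on a nonempty open set of forms are exactly the integers from $2^{n-1}$ to $\py(n,2d)$ \cite[Section 2]{Sch}. So for $n\ge n_0$ and almost all $d$, Theorem \ref{mainthm} determines all these typical lengths.
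\end{remark}

\begin{remark}
Two cases are not decided here. For $n\ge n_0$ and large $d$, if the fractional part of $\Lambda$ is smaller than $d^{-1000}$, then the theorem leaves the two values $\lfloor\Lambda\rfloor-1$ and $\lfloor\Lambda\rfloor$. We expect that only finitely many $d$ have this property for each $n$, but we cannot prove it. We also do not know whether Theorem \ref{mainthm}\,\eqref{main2} holds with $n_0=4$.
\end{remark}

\end{document}
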